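# The intermittency phase diagram of the semi-discrete parabolic Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the parabolic Anderson model
$$\partial_t u_t(x)=(\mathscr Lu_t)(x)+\sqrt b\,u_t(x)\,\partial_tB_t(x)$$
on $\mathbf Z^d$, and let $\gamma(q,b)$ be its moment Lyapunov exponent of real order $q>0$. We prove that, in every dimension, $\gamma$ is real-analytic and strictly convex in $q$, and infinitely differentiable in $(q,b)$, outside a closed region on which it vanishes. That region does not meet the phase in which the solution decays exponentially. Thus small moments never freeze on $\mathbf Z^d$, although they do on trees. The proof gives exact asymptotics for the moments and for the upper large deviations. When $d\ge3$, we show that the critical noise level of the $q$th moment is strictly decreasing for $q\ge1+2/d$, which settles a conjecture of Greven and den Hollander for this model. We also find the critical exponent of every moment of order $q>1+2/d$.

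*MSC.* Primary 60K37, 60H25; secondary 60F10, 82B44.

*Key words.* Parabolic Anderson model, Lyapunov exponents, intermittency, directed polymers, spectral gap, critical exponents.

## 1. Introduction

### Model and motivation

This paper is about the infinite system of Itô equations
$$du_t(x)=(\mathscr Lu_t)(x)\,dt+\sqrt b\,u_t(x)\,dB_t(x),\qquad u_0\equiv1.\tag{PAM}$$
Here $x\in\mathbf Z^d$, the $B(x)$ are independent Brownian motions, $b>0$ is the noise level, and $\mathscr L$ generates the rate-one simple random walk $X$. It is the basic example of the semi-discrete stochastic heat equations of Georgiou, Joseph, Khoshnevisan and Shiu [12]. Its growth is described by the exponents
$$\gamma(q,b):=\lim_{t\to\infty}t^{-1}\log\mathrm E\big(u_t(x)^q\big),\qquad \lambda(b):=\lim_{t\to\infty}t^{-1}\log u_t(x)\quad\text{a.s.};$$
see [6, 9]. The function $q\mapsto\gamma(q,b)$ is convex, vanishes at $0$ and $1$, and has slope $\lambda(b)\le0$ at the origin. Intermittency of order $q$ means that $\gamma(q,b)/q$ is strictly increasing there. It therefore begins at
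$$q_*(b):=\sup\{q\ge0:\ \gamma(q,b)=\lambda(b)q\}.$$

Carmona and Molchanov [6] and Greven and den Hollander [13] analyzed integer $q$, for which $\gamma$ is the top of the spectrum of a $q$-particle Schrödinger operator. In [12] the growth $\gamma\asymp q^2$ is extended to nonlinear equations, and it is pointed out how little is known beyond such bounds. Exact formulas exist for some integrable one-dimensional models [4, 10]. The three questions below call for other methods.

The first is whether small moments *freeze*. On a tree, in strong disorder, the analogue of $q_*$ lies strictly between $0$ and $1$. All moments of lower order are then governed by typical realizations. This is the glassy phase of Derrida and Spohn [11], and one might expect it on $\mathbf Z^d$ for large $d$. We prove that it occurs in no dimension.

The second is whether further phase transitions occur inside the intermittent region. We prove that none do. For products of random matrices of a fixed size, analyticity in $q$ comes from a spectral gap on a compact projective space; see Guivarc'h and Le Page [14]. We follow that scheme, but the state space is not compact, since mass can spread out or split into distant clusters. For $q<1$, spread-out profiles even have larger moments than concentrated ones of the same mass. We overcome this by measuring profiles in $\ell^r$ with $r<q$. The absence of freezing is exactly what makes spreading unfavorable in that space. As a consequence, the logarithmic upper-deviation estimates of Cranston, Gauthier and Mountford [8] are sharpened to exact asymptotics.

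The third concerns the thresholds
$$b_q:=\sup\{b\ge0:\ \gamma(q,b)=0\}\qquad(q>1)$$
in dimensions $d\ge3$. Greven and den Hollander [13] conjectured that $b_2>b_3>b_4>\cdots$. We prove this for (PAM), and determine how $\gamma(q,b)$ vanishes at $b_q$ for all real $q>1+2/d$.

The closest earlier work concerns discrete-time directed polymers. There, Junk [15] showed that weak disorder implies bounded moments of every order below $1+2/d$. He also showed [16] that the integrability exponent is right-continuous where it lies in $(1+2/d,2]$. Junk and Lacoin proved that strong disorder implies exponential decay [17], found the tail of the partition function in weak disorder [18], and proved a local limit theorem throughout weak disorder [19]. Lacoin [22] showed that the transition is of infinite order for the free energy and for moments of order $q\in(1,1+2/d)$. The counting of favorable regions in Section 4 adapts an idea of [15, 17]. Lemmas 7.1–7.3 are continuous-time counterparts of results in [17–19].

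## 2. Results

Set $q_c:=1+2/d$.

**Theorem 2.1 (No freezing).** *For every $d\ge1$ and $b>0$, exactly one of the following holds:*

1. *$\lambda(b)<0$ and $q_*(b)=0$;*
2. *$\lambda(b)=0$ and $q_c\le q_*(b)<\infty$.*

*There is $b_c\in[0,\infty)$ such that the second case holds if and only if $b\le b_c$. Moreover, $b_c>0$ if and only if $d\ge3$.*

The new assertion is the first case. The second is the analogue of [15, 17]. That $b_c=0$ for $d\le2$ is the analogue of theorems of Comets and Vargas [7] and Lacoin [21].

The next theorem is our main result.

**Theorem 2.2 (Analyticity).** *For every $d\ge1$, the set $\mathscr D:=\{(q,b):b>0,\ q>q_*(b)\}$ is open, and $\gamma\in C^\infty(\mathscr D)$. On $\mathscr D$, the function $\gamma$ is real-analytic in $q$, and $\partial_q^2\gamma>0$. For each $(q,b)\in\mathscr D$ there are $c(q,b)>0$ and $\delta>0$ such that*
$$\mathrm E\big(u_t(x)^q\big)=c(q,b)\,e^{\gamma(q,b)t}\big(1+O(e^{-\delta t})\big)\qquad(t\to\infty).$$

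When $d\le2$, or when $b>b_c$, this covers every $q>0$. Off $\mathscr D$, the function $\gamma$ is zero.

**Corollary 2.3 (Exact large deviations).** *Let $(q,b)\in\mathscr D$ and $a:=\partial_q\gamma(q,b)$. Then*
$$\mathrm P\{u_t(x)>e^{at}\}\sim\frac{c(q,b)}{q\sqrt{2\pi t\,\partial_q^2\gamma(q,b)}}\;e^{-t[qa-\gamma(q,b)]}\qquad(t\to\infty).$$
*If $b>b_c$, then every $a>\lambda(b)$ arises in this way.*

We turn to the boundary of $\mathscr D$.

**Theorem 2.4 (Strict ordering).** *Let $d\ge3$. Then $q_*$ is a decreasing homeomorphism from $(0,b_c]$ onto $[q_c,\infty)$. Hence $b_q=b_c$ for $1<q\le q_c$, and $q\mapsto b_q$ is continuous and strictly decreasing on $[q_c,\infty)$. In particular, $b_2>b_3>b_4>\cdots$.*

**Theorem 2.5 (Critical exponents).** *Let $d\ge3$ and $q>q_c$. As $\varepsilon\downarrow0$,*
$$\gamma(q,b_q+\varepsilon)\asymp\gamma(q+\varepsilon,b_q)\asymp
\begin{cases}\varepsilon^{2/[d(q-1)-2]}&\text{if }q<1+4/d,\\ \varepsilon/\log(1/\varepsilon)&\text{if }q=1+4/d,\\ \varepsilon&\text{if }q>1+4/d.\end{cases}$$

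**Example 2.6.** Take $d=3$. For $5/3<q<7/3$ the exponent is $2/(3q-5)$, which takes every value in $(1,\infty)$. At $q=2$ it equals $2$, in agreement with the classical two-particle computation. For $q>7/3$ the transition is of first order.

**Remark 2.7.** We do not prove analyticity in $b$, or regularity of $\lambda$, which corresponds to the limit $q\downarrow0$. Nor do we study the order of the transition across the segment $\{b=b_c,\ q\le q_c\}$, for which see [22].

*Organization of the paper.* Section 3 collects moment inequalities, and Section 4 proves Theorem 2.1. Section 5 establishes a spectral gap, from which Section 6 derives Theorem 2.2 and its corollary. Section 7 contains estimates for $b\le b_c$. These lead to Theorems 2.4 and 2.5 in Sections 8 and 9.

## 3. Preliminaries

We often omit $b$ from the notation. Constants $c,C\in(0,\infty)$ may change from line to line. They do not depend on time or on initial profiles. The norm or quasi-norm of $\ell^r(\mathbf Z^d)$ is $\|\cdot\|_r$.

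### 3.1. The propagator

Let $p_t$ and $P_t$ be the transition function and semigroup of $X$. Recall that $\|p_t\|_k^k\asymp(1+t)^{-d(k-1)/2}$ for $k\ge1$, and $\|p_t\|_\infty\asymp(1+t)^{-d/2}$. Define
$$K_{s,t}(x,y):=\mathrm E^X\Big(e^{\sqrt b\int_s^tdB_r(X_r)-b(t-s)/2};\ X_t=y\ \Big|\ X_s=x\Big),\qquad K_t:=K_{0,t}.$$
These positive matrices satisfy $K_{r,s}K_{s,t}=K_{r,t}$ and $\mathrm EK_t=P_t$. They are independent over disjoint time intervals, and the law of each is invariant under translation and transposition. The solution started from $v$ is $vK_t$. Put
$$U_t:=\delta_0K_t,\qquad W_t:=\|U_t\|_1,\qquad m_t:=\|U_t\|_\infty .$$
The solution $u_t(x)$ of (PAM) has the law of $W_t$. The process $W$ is a continuous martingale, with $d\langle W\rangle_t=b\|U_t\|_2^2\,dt$.

The path that does not jump, and Minkowski's inequality, give respectively
$$U_t(0)\ge e^{\sqrt bB_t(0)-(1+b/2)t},\qquad \|U_t(x)\|_{L^k}\le p_t(x)e^{bkt/2}\quad(k\ge1).\tag{3.1}$$
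The number of jumps is Poisson. Therefore, for all $r>0$ and $k\ge1$,
$$\Big\|\sum_{|x|>t^2}U_t(x)^r\Big\|_{L^k}\le Ce^{-t^2}.\tag{3.2}$$

Finally, $\mathrm EW_t^2=\mathrm Ee^{bL_t}$, where $L_t$ is the collision local time of two independent walks. It is classical that $\gamma(2,b)>0$ if and only if $b>b_2=1/\int_0^\infty p_{2s}(0)\,ds$; see [6, 13].

### 3.2. Moment inequalities

**Lemma 3.1.** *Let $q>0$ and $0<r\le1$. Both $t^{-1}\log\mathrm E\|U_t\|_r^q$ and $t^{-1}\log\mathrm Em_t^q$ converge to $\gamma(q)$. Moreover:*

*(a) $\mathrm E(e^{-\gamma(q)\tau}m_\tau^q;\ \tau<\infty)\le1$ for every stopping time $\tau$.*

*(b) If $r\le q$, then $\mathrm E\|vK_t\|_r^q\le\|v\|_r^q\,\mathrm E\|U_t\|_r^q$ for all $v\in\ell^r$, and $\mathrm E\|U_t\|_r^q\ge e^{\gamma(q)t}$.*

*(c) $\lambda q\le\gamma(q)\le\lambda q+bq^2/2$, and $\gamma(q)\ge bq(q-1)/2-q$. The functions $\gamma(q,b)$ and $\lambda(b)$ are locally Lipschitz.*

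*Proof.* Restarting from a site that attains $m_t$ shows that $g(t):=\mathrm Em_t^q$ is supermultiplicative. So it has a growth rate $\gamma$, and $c_\varepsilon e^{-\varepsilon t}\le e^{-\gamma t}g(t)\le1$ for every $\varepsilon>0$. By (3.2), $\mathrm E\|U_t\|_r^q$ has the same rate.

For (a) we may assume that $\tau\le T$. Let $a$ be the expectation in question. Restart $n$ times from a maximizing site, using independent copies of $\tau$, and then continue until time $nT$. This gives $1\ge e^{-\gamma nT}g(nT)\ge a^nc_\varepsilon e^{-\varepsilon nT}$. Hence $a\le1$.

For (b), apply Minkowski's inequality in $L^{q/r}$ to
$$\|vK_t\|_r^r\le\sum_x|v(x)|^r\,\|\delta_xK_t\|_r^r.\tag{3.3}$$
In particular $\mathrm E\|U_t\|_r^q$ is submultiplicative, which gives the lower bound.

For (c), note that $\log W_t$ is $\sqrt{bt}$-Lipschitz in the Cameron–Martin norm. Gaussian concentration gives $0\le\log\mathrm EW_t^q-q\,\mathrm E\log W_t\le bq^2t/2$. The next bound follows from (3.1). By Hölder's inequality, $\gamma(q,\beta^2)+q\beta^2/2$ is separately convex in $q$ and $\beta$, and $\lambda(\beta^2)+\beta^2/2$ is convex. Such functions are locally Lipschitz. ∎

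### 3.3. Changing the noise level

If $b\le b'$, then the Ornstein–Uhlenbeck operator with correlation $\sqrt{b/b'}$ maps $W_t$ at level $b'$ to $W_t$ at level $b$. Nelson's hypercontractivity theorem [23] therefore gives, for $q,q'>1$,
$$\frac{\gamma(q',b)}{q'}\le\frac{\gamma(q,b')}{q}\qquad\text{if }b\le b'\text{ and }(q'-1)b\le(q-1)b'.\tag{3.4}$$

Next fix $q>1$ and nonnegative profiles $v,f$. Use noise level $b'$ before time $s$ and $b''$ after it, and let $Z:=\langle vK_{0,s},K_{s,t}f\rangle$. Gaussian integration by parts yields
$$\frac{d}{ds}\mathrm EZ^q=(b'-b'')\frac{q(q-1)}2\,\mathrm E\,\Phi(vK_{0,s},K_{s,t}f),\tag{3.5}$$
where $\Phi(w,\rho):=\langle w,\rho\rangle^{q-2}\sum_xw(x)^2\rho(x)^2$. Define
$$J_q(w):=\|w\|_q^q\quad(q\le2),\qquad J_q(w):=\|w\|_1^{q-2}\|w\|_2^2\quad(q\ge2).$$
In both cases $J_q(w)\ge\|w\|_q^q$. For any measure $\mu$ on nonnegative profiles,
$$\int\Phi(w,\rho)\,\mu(d\rho)\le J_q(w)\sup_x\int\rho(x)^q\,\mu(d\rho).\tag{3.6}$$
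For $q\le2$ this holds because $\Phi(w,\rho)\le\sum_xw(x)^q\rho(x)^q$. For $q>2$, use Hölder's inequality with exponents $q/(q-2)$ and $q/2$, and then Minkowski's inequality.

## 4. Proof of Theorem 2.1

Write $\theta:=q_*(b)$, which is finite by Lemma 3.1(c). Let $V_t:=e^{-\lambda t}U_t$ and $V^*:=\sup_t\|V_t\|_\infty$. Since $\gamma(\theta)=\lambda\theta$, Lemma 3.1(a) gives
$$\mathrm P\{V^*\ge y\}\le y^{-\theta}\qquad(y\ge1).\tag{4.1}$$
The next lemma shows that this exponent is almost attained within a small space-time box. If $0<\theta<q_c$, there will be so many available boxes that (4.1) fails.

**Lemma 4.1.** *For every $\varepsilon>0$ there is $C$ with the following property. For all large $L$ there is an event of probability at least $e^{-(\theta+\varepsilon)L}$, determined by the noise in $[0,CL]\times[-CL,CL]^d$, on which $\sup_{t\le CL}\|V_t\|_\infty\ge e^L$.*

*Proof.* Let $q:=\theta+\varepsilon/2$, so that $\gamma(q)>\lambda q$. Choose $t_1$ with $\mathrm E\|V_{t_1}\|_\infty^q>1$. Define $e^\xi$ as $\|V_{t_1}\|_\infty$, but using only paths that stay in $[-R,R]^d$. For large $R$, the convex function $\phi(y):=\log\mathrm Ee^{y\xi}$ satisfies $\phi(q)>0$. Hence $\phi'(q)>0$.

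Restarting $n$ times from a maximizing site gives $\log\|V_{nt_1}\|_\infty\ge\xi_1+\dots+\xi_n$, where the $\xi_i$ are independent copies of $\xi$. By Cramér's theorem, this sum exceeds $n\phi'(q)$ with probability $\exp\{-n[q\phi'(q)-\phi(q)+o(1)]\}$. Take $n:=\lceil L/\phi'(q)\rceil$. ∎

*Proof of Theorem 2.1.* Suppose that $0<\theta<q_c$, and put $\kappa:=1-d(\theta-1)_+/2>0$. For $0<q<\theta$ and $t\ge1$,
$$\sum_x\mathrm EV_t(x)^q\ge ct^{\kappa-1}.\tag{4.2}$$
Indeed, if $q\le1$, then the sum is at least $1$, by Lemma 3.1(b) with $r=q$. If $q>1$, then $\lambda=0$, and Jensen's inequality bounds the sum below by $\|p_t\|_q^q$.

Choose constants in the following order:

- $a:=(4d+4)/\theta$;
- $q\in(\theta/2,\theta)$ with $a(\theta-q)\le\kappa/4$;
- $A:=(2d+2)/(\theta-q)$ and $A':=A+(2d+1)/\theta$;
- $\varepsilon:=\kappa/[4(A'+a)]$.

For large $T$ and $t\in[T/2,T]$, define
$$G_t:=\{x:\ |x|\le T^2,\ V_t(x)\ge T^{-a}\},\qquad E_t:=\Big\{\sup_{s\le t}\|V_s\|_\infty\le T^A\Big\}.$$
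By (3.2), the sites with $|x|>T^2$ contribute $O(T^{-2})$ to (4.2). The other sites outside $G_t$ contribute at most $CT^{2d-aq}\le CT^{-2}$. By (4.1), the sites of $G_t$ contribute at most $CT^{2d-A(\theta-q)}=CT^{-2}$ on the complement of $E_t$. Consequently,
$$\mathrm E\Big(\sum_{x\in G_t}V_t(x)^q;\ E_t\Big)\ge cT^{\kappa-1}.\tag{4.3}$$

Let $y:=T^{A'}$, and let $\tau$ be the first time that $\|V\|_\infty$ reaches $y$. Condition on the noise up to time $t$, and suppose that $E_t$ holds. Apply Lemma 4.1 at each $x\in G_t$, with $e^L=y/V_t(x)$. All these values of $L$ are of order $\log T$. So there is an integer $\ell=O(\log T)$ such that the resulting event depends only on the noise in $[t,t+\ell]\times(x+[-\ell,\ell]^d)$. It implies $\tau\in(t,t+\ell]$, and its probability is at least
$$\pi_x:=\big(V_t(x)/y\big)^{\theta+\varepsilon}\ge y^{-\theta}\,T^{-\kappa/2}\,V_t(x)^q.$$
Our choice of $A'$ ensures that $\sum_{x\in G_t}\pi_x\le1$. Events attached to sites in the same class modulo $2\ell+1$ are independent. Hence their union has conditional probability at least $c\ell^{-d}\sum_{x\in G_t}\pi_x$.

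Now use (4.3) and sum over the multiples $t$ of $\ell$ in $[T/2,T]$. We obtain
$$\mathrm P\{\tau<\infty\}\ge c\,\ell^{-d-1}\,T^{\kappa/2}\,y^{-\theta},$$
which contradicts (4.1) for large $T$.

Thus $\theta=0$ or $\theta\ge q_c$. In the first case $\lambda<\gamma(1)=0$, and in the second $\lambda=\gamma(1)=0$. By convexity, the second case is equivalent to $\gamma(q_c,b)=0$. The function $\gamma(q_c,\cdot)$ is continuous, nondecreasing and eventually positive, by Lemma 3.1(c) and (3.4). This defines $b_c$. If $d\le2$, then $q_c\ge2$ and $b_2=0$, so $b_c=0$. If $d\ge3$, then $q_c<2$, so $b_c\ge b_2>0$. ∎

## 5. A spectral gap theorem

The set $\mathscr D=\{\gamma(q,b)>\lambda(b)q\}$ is open. Fix $(q,b)\in\mathscr D$ and $r\in(0,1]$ with $r<q$. Write $\gamma:=\gamma(q)$ and $k:=q/r>1$. Since $\gamma(\cdot)$ is convex and is not linear on $[0,q]$,
$$k\,\gamma(r)<\gamma.\tag{5.1}$$

For a profile $u$, we write in this section and the next
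$$|u|:=\sum_x|u(x)|^r,\qquad N(u):=|u|^k .$$
The cone $\mathscr C:=\{u\ge0:0<|u|<\infty\}$ is separable for the metric $|u-v|$. Let $\mathscr B$ be the Banach space of complex functions $\varphi$ on $\mathscr C$ that are invariant under translations and positive scalings, with finite norm
$$\|\varphi\|:=\|\varphi\|_\infty+\operatorname{Lip}\varphi,\qquad \operatorname{Lip}\varphi:=\sup_{u\le v,\ u\ne v}\frac{|v|\,|\varphi(v)-\varphi(u)|}{|v-u|}.$$
Passing through $u\vee v$ shows that $|\varphi(v)-\varphi(u)|\le\operatorname{Lip}\varphi\cdot|v-u|/|v|$ for all $u,v\in\mathscr C$. For $\operatorname{Re}z>r$, define the semigroup
$$Q^z_t\varphi(u):=\mathrm E\Big(\big(|uK_t|/|u|\big)^{z/r}\varphi(uK_t)\Big).$$

**Theorem 5.1 (Spectral gap).** *As $t\to\infty$, the operators $e^{-\gamma t}Q_t^q$ on $\mathscr B$ converge exponentially fast in norm to a projection of rank one. If $\operatorname{Re}z=q$ and $z\ne q$, then $e^{-\gamma t}Q_t^z$ converges exponentially fast to zero.*

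The proof rests on three lemmas. Their constants can be chosen uniformly in a neighborhood of $(q,b)$. The only point where this needs comment is the choice of $t_0$ and $\eta$ below, for which we use the following observation. Let $K'$ be the propagator at level $b'$, driven by the same noise. By (3.1) and the argument for (3.3), for fixed $t$ and $j\ge1$,
$$\sup_{|u|=1}\big\|\,|uK_t'-uK_t|\,\big\|_{L^j}\to0\qquad(b'\to b).\tag{5.2}$$

Write $T_tF(u):=e^{-\gamma t}\mathrm EF(uK_t)$. Call $u$ *$\eta$-diffuse* if $\|u\|_\infty^r<\eta|u|$.

**Lemma 5.2.** *There are $t_0,\eta>0$ such that $T_{t_0}N\le N/2$ on $\eta$-diffuse profiles. Moreover, $T_tN\le CN$ for all $t$. There is a translation-invariant function $h$, homogeneous of degree $q$, such that*
$$T_th=h,\qquad \|u\|_\infty^q\le h(u)\le CN(u),\qquad \bar h:=h/N\in\mathscr B .$$

*Proof.* Let $\Omega_t(x):=|\delta_xK_t|$. If $|u|=1$, then (3.3) bounds $|uK_t|$ by the average $\sum_xu(x)^r\Omega_t(x)$. The field $\Omega_t$ is stationary, and $\Omega_t(0)$ can be approximated in $L^k$ by bounded functions of finitely many Brownian motions. So this average tends to $\mathrm E\Omega_t(0)$ in $L^k$ as $\|u\|_\infty\to0$. By Lemma 3.1 and (5.1), $(\mathrm E\Omega_{t_0}(0))^k\le e^{\gamma t_0}/4$ for some $t_0$. This proves the first claim with $1/3$ in place of $1/2$. By (5.2), it holds with $1/2$ for nearby parameters.

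It follows that, for all $u$,
$$T_{t_0}N(u)\le\tfrac12N(u)+C\|u\|_\infty^q.\tag{5.3}$$
Together with Lemma 3.1(a), this shows that $T_tN(\delta_0)$ is bounded. Lemma 3.1(b) then gives $T_tN\le CN$, also for signed profiles. By Hölder's inequality,
$$e^{-\gamma t}\,\mathrm E\big(|vK_t|^{k-1}|wK_t|\big)\le C|v|^{k-1}|w|.\tag{5.4}$$
Therefore the functions $t^{-1}\int_0^tT_sN\,ds$ are uniformly Lipschitz on bounded sets. Let $h$ be a pointwise limit along some sequence $t\to\infty$. Dominated convergence gives $T_th=h$. The function $h$ is nondecreasing, and $h(\delta_0)\ge1$ by Lemma 3.1(b). This gives the lower bound on $h$. ∎

For $0<\varepsilon\le1/2$, call $u$ *$\varepsilon$-peaked at $x$* if $\sum_{y\ne x}u(y)^r\le\varepsilon|u|$. Let $\sigma$ be the first positive multiple of $t_0$ at which $uK_t$ is $\varepsilon$-peaked at some site.

**Lemma 5.3.** *For all $u\in\mathscr C$ and $t\ge0$,*
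$$e^{-\gamma t}\mathrm E\big(N(uK_t);\sigma>t\big)\le C_\varepsilon e^{-c_\varepsilon t}N(u),\qquad \mathrm E\big(e^{-\gamma\sigma}N(uK_\sigma);\sigma<\infty\big)\le CN(u),$$
*where $C$ does not depend on $\varepsilon$.*

*Proof.* On peaked profiles $N\le2^kh$. So the second bound follows by stopping the martingale $e^{-\gamma t}h(uK_t)$.

For the first, suppose that $u(x)^r\ge\eta|u|$. Write $v_s:=uK_s$ and
$$\mathscr E_s:=\exp\big\{\sqrt b\,[B_{t_0}(x)-B_s(x)]-(1+b/2)(t_0-s)\big\}.$$
Then $v_{t_0}(x)\ge v_s(x)\mathscr E_s$. Let $\tilde K$ be the propagator restricted to paths that avoid $x$. It is independent of $B(x)$. Decomposing at the last exit from $x$ gives, for $y\ne x$,
$$v_{t_0}(y)=(u\tilde K_{t_0})(y)+\frac1{2d}\sum_{x'\sim x}\int_0^{t_0}v_s(x)\,\tilde K_{s,t_0}(x',y)\,ds .$$
For every $D>0$, there is positive probability that $\mathscr E_s\ge\frac12e^{D(t_0-s)}$ for all $s\le t_0$. On that event,
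$$\mathrm E\Big(\frac{v_{t_0}(y)}{v_{t_0}(x)}\,\Big|\,B(x)\Big)\le2e^{-Dt_0}\frac{(uP_{t_0})(y)}{u(x)}+\frac2D\max_{x'\sim x,\ s\le t_0}p_s(y-x').$$
The $r$th powers of the right side have sum at most $CD^{-r}$. Choose $D$ large and apply the inequalities of Jensen and Markov. We find that, with probability at least $c_\varepsilon$, the profile $v_{t_0}$ is $\varepsilon$-peaked and $v_{t_0}(x)\ge u(x)/2$. In that case $h(v_{t_0})\ge c\,h(u)$.

Let $\tilde T$ be $T_{t_0}$ with the expectation restricted to outcomes that are not $\varepsilon$-peaked. Let $I$ be the indicator of the profiles that are not $\eta$-diffuse. We have shown that
$$\tilde Th\le h-c_\varepsilon hI,\qquad \tilde TN\le\tfrac12N+ChI .$$
Put $a:=c_\varepsilon/C$. Since $h\le CN$,
$$\tilde T(h+aN)\le h+\tfrac12aN\le(1-c'_\varepsilon)(h+aN).$$
Iterate this, and use $T_tN\le CN$ between multiples of $t_0$. ∎

**Lemma 5.4.** *Let $\operatorname{Re}z=q$ and $S_t:=e^{-\gamma t}Q_t^z$. There is a bounded function $\varepsilon_t$, tending to $0$ as $t\to\infty$, such that*
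$$\|S_t\varphi\|_\infty\le C\|\varphi\|_\infty,\qquad \operatorname{Lip}S_t\varphi\le\varepsilon_t\operatorname{Lip}\varphi+C_z\|\varphi\|_\infty .$$

*Proof.* The first bound is contained in Lemma 5.2. For the second, let $u\le v$, $|v|=1$ and $w:=v-u$. By the first bound we may assume that $|w|\le1/2$, so that $|u|\ge1/2$. Write $u',v',w'$ for the images of $u,v,w$ under $K_t$. By (5.4),
$$e^{-\gamma t}\,\mathrm E\Big|\,|v'|^{z/r}-\big(|u'|/|u|\big)^{z/r}\Big|\le C_z|w| .$$
It remains to estimate $e^{-\gamma t}\mathrm E(|v'|^k|\varphi(v')-\varphi(u')|)$.

Let $\Delta(f):=\inf_{a\in\mathbf R}|f-av'|$. We claim that
$$|v'|\,|\varphi(v')-\varphi(u')|\le2\Delta(w')\operatorname{Lip}\varphi+16\,|w'|\,\|\varphi\|_\infty.\tag{5.5}$$
This is clear if $|w'|\ge|v'|/8$. Otherwise, every $a$ with $|w'-av'|\le|w'|$ lies in $[-1/4,1/4]$, and (5.5) follows by comparing $u'$ with $(1-a)v'$.

The last term of (5.5) is handled by (5.4). Since $\Delta(w')\le\sum_xw(x)^r\Delta(\delta_xK_t)$, it now suffices to prove that
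$$\sup_{|v|=1}\sup_x\ e^{-\gamma t}\,\mathrm E\big(|vK_t|^{k-1}\Delta(\delta_xK_t)\big)\to0.\tag{5.6}$$

Apply Lemma 5.3 to $v+\delta_x$. The event $\{\sigma>t\}$ contributes at most $C_\varepsilon e^{-c_\varepsilon t}$ to (5.6). On $\{\sigma\le t\}$, let $y$ be the peak, and put $n:=|(v+\delta_x)K_\sigma|$.

If $|vK_\sigma|\le2\sqrt\varepsilon\,n$, set $a:=0$. Otherwise $(vK_\sigma)(y)^r\ge\sqrt\varepsilon\,n$, and we choose $a$ so that $(\delta_x-av)K_\sigma$ vanishes at $y$. Then $a^r\le\varepsilon^{-1/2}$, so that $|(\delta_x-av)K_\sigma|\le2\sqrt\varepsilon\,n$. In both cases,
$$|vK_\sigma|^{k-1}\,|(\delta_x-av)K_\sigma|\le C\varepsilon^{\min(1,k-1)/2}\,n^k .$$
By the strong Markov property, (5.4) and Lemma 5.3, the event $\{\sigma\le t\}$ contributes at most $C\varepsilon^{\min(1,k-1)/2}$. Let $t\to\infty$, and then $\varepsilon\to0$. ∎

*Proof of Theorem 5.1.* Fix $z$ with $\operatorname{Re}z=q$. By Lemma 5.4, the semigroup $S_t$ is bounded on $\mathscr B$.

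We first show that $S_1$ is quasi-compact. Let $\|\varphi\|\le1$, and apply the strong Markov property to $S_t\varphi(u)$ at time $\sigma$. On an $\varepsilon$-peaked profile, $S_{t-\sigma}\varphi$ differs from $S_{t-\sigma}\varphi(\delta_0)$ by at most $C\varepsilon$. So by Lemma 5.3, for a large integer $t$, the finitely many numbers $S_{t-jt_0}\varphi(\delta_0)$ determine $S_t\varphi$, linearly and boundedly, up to a uniform error $C\varepsilon$.

The image of the unit ball under $S_t$ is therefore a finite union of sets of $\|\cdot\|_\infty$-diameter at most $C\varepsilon$. By Lemma 5.4, its image under $S_{2t}$ is a finite union of sets of $\|\cdot\|$-diameter at most $C(\varepsilon+\varepsilon_t)$. We can make this less than $1$. By Nussbaum's theorem [24], the essential spectral radius of an operator is at most the radius of any finite cover of the image of the unit ball. Thus $S_1$ has essential spectral radius less than $1$.

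It follows that $\mathscr B=E\oplus E'$, where $E$ is finite dimensional and $S_t$ decays exponentially on $E'$. On $E$, the operator $S_1$ is diagonalizable with eigenvalues of modulus one. Both subspaces are invariant under every $S_t$. The restrictions of the $S_t$ to $E$ generate a bounded commutative group. Hence $E$ has a basis of joint eigenvectors.

Let $\varphi\ne0$ satisfy $S_t\varphi=\chi(t)\varphi$, where $|\chi(t)|=1$. Put $F(u):=|u|^{z/r}\varphi(u)$ and $a:=F(\delta_0)/h(\delta_0)$. Then $T_tF=\chi(t)F$. On $\varepsilon$-peaked profiles, $|F|\le(|a|+C\varepsilon)h$. By optional stopping at $\sigma$ and Lemma 5.3, the same bound holds everywhere. Hence $|F|\le|a|h$, and in particular $a\ne0$.

Since $|T_tF(\delta_0)|=|a|\,T_th(\delta_0)$, we must have
$$F(U_t)=a\,\chi(t)\,h(U_t)\qquad\text{a.s.}$$
By the Cameron–Martin theorem, this remains true when a constant drift $D$ is added to $B(0)$. As $D\to\infty$, the profile $e^{-\sqrt bDt}U_t$ then decreases to $\zeta\delta_0$, where $\zeta:=e^{\sqrt bB_t(0)-(1+b/2)t}$. The convergence also holds in $\mathscr C$. Therefore $(e^{\sqrt bDt}\zeta)^{z-q}\to\chi(t)$ almost surely, along integer $D$. Because $\zeta$ is lognormal, this forces $z=q$ and $\chi(t)=1$.

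So $E=\{0\}$ when $z\ne q$. When $z=q$, the space $E$ consists of fixed vectors, and evaluation at $\delta_0$ is injective on it. Thus $E=\mathbf C\bar h$. ∎

## 6. Proof of Theorem 2.2

### 6.1. Dependence on the order of the moment

Repeat the proof of Lemma 5.4 at a fixed time, with the trivial bound $\Delta(w')\le|w'|$. It shows that $\|Q_t^z\|$ is locally bounded in $t\ge0$ and in $z$, for $\operatorname{Re}z>r$. Each $Q^z_t\varphi(u)$ is holomorphic in $z$. Hence $z\mapsto Q_t^z$ is holomorphic in operator norm.

By Theorem 5.1 and analytic perturbation theory [20, Chapter VII], for $z$ near $q$ the operator $Q_1^z$ has a simple eigenvalue $e^{\Gamma(z)}$ with spectral projection $\Pi_z$. Both are holomorphic, and $\|Q_t^z(1-\Pi_z)\|\le Ce^{(\gamma(q)-\delta)t}$. For real $z$, Theorem 5.1 shows that $\Gamma(z)=\gamma(z)$ and $Q_t^z\Pi_z=e^{t\Gamma(z)}\Pi_z$. The last identity extends to complex $z$ by analytic continuation. In particular, $\gamma$ is real-analytic at $q$.

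The function $\varphi_z(u):=(\|u\|_1^r/|u|)^{z/r}$ belongs to $\mathscr B$. Therefore, uniformly for $z$ near $q$,
$$\mathrm EW_t^z=Q_t^z\varphi_z(\delta_0)=c(z)e^{t\Gamma(z)}+O\big(e^{(\gamma(q)-\delta)t}\big),\tag{6.1}$$
where $c(\cdot)$ is holomorphic. Since $m_t\le W_t$, inequality (5.3) yields
$$1\le\limsup_{t\to\infty}T_tN(\delta_0)\le2C\,c(q).\tag{6.2}$$
Thus $c(q)>0$.

Let $\mathrm P_t^q$ have density $W_t^q/\mathrm EW_t^q$. By (6.1), the variance of $\log W_t$ under $\mathrm P_t^q$ is $t\gamma''(q)+O(1)$. If $\gamma''(q)$ were zero, then the characteristic function of $\log W_t$ would stay away from zero at some small $\omega\ne0$. But it equals $\mathrm EW_t^{q+i\omega}/\mathrm EW_t^q$, which tends to zero by Theorem 5.1. Hence $\gamma''(q)>0$.

### 6.2. Dependence on the noise level

We first show that the rate of convergence is locally uniform. Let $S_t:=e^{-\gamma t}Q_t^q$, and write its limit as $\varphi\mapsto\nu(\varphi)\bar h$. Primes refer to nearby parameters $(q',b')$, with the same $r$.

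Given $\varepsilon>0$, choose $n$ such that $\varepsilon_n\le\varepsilon$ and $\|S_n\varphi-\nu(\varphi)\bar h\|_\infty\le\varepsilon\|\varphi\|$. By (5.2), if $(q',b')$ is close enough to $(q,b)$, then
$$\|S_n'\varphi-\nu(\varphi)\bar h\|_\infty\le2\varepsilon\|\varphi\|.$$
Take $\varphi=\bar h'$. We get $\|\bar h'-\nu(\bar h')\bar h\|_\infty\le C\varepsilon$, and evaluation at $\delta_0$ gives $|\nu(\bar h')|\ge c$. So for every $\varphi$, the function $S'_n\varphi-\nu(\varphi)\bar h'/\nu(\bar h')$ has supremum at most $C\varepsilon\|\varphi\|$ and norm at most $C\|\varphi\|$. By Lemma 5.4, its image under $S_n'$ has norm at most $C\varepsilon\|\varphi\|$.

For small $\varepsilon$, the operator $S'_{2n}$ thus has norm at most $1/2$ on $\mathscr B/\mathbf C\bar h'$. It follows that $\|S'_{t+1}-S'_t\|\le Ce^{-ct}$, uniformly near $(q,b)$.

Put $a_n(q,b):=\log\mathrm EW_n^q$. The last bound and (6.2) show that, locally uniformly on $\mathscr D$,
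$$a_{n+1}-a_n=\gamma+O(e^{-cn}).\tag{6.3}$$

Next we bound the derivatives of $a_n$. By repeated Gaussian integration by parts, $\partial_b^j\mathrm EW_n^z$ is a finite linear combination of terms $\mathrm E(W_n^zG)$, with coefficients polynomial in $z$. Each $G$ is the average of a product of $j$ collision local times, taken over independent paths from the polymer measure. Thus $0\le G\le n^j$, and
$$|\partial_b^j\,\mathrm EW_n^z|\le C_jn^j\,\mathrm EW_n^{\operatorname{Re}z}.$$
If $|z-q|\le1/n$, then $\mathrm EW_n^{\operatorname{Re}z}\le C\,\mathrm EW_n^q$, by (6.3) and Lemma 3.1(c). Cauchy's estimate now shows that all derivatives of $a_n$ of total order $j$ are locally $O(n^j)$.

Hence $a_{n+2}-2a_{n+1}+a_n$ is exponentially small in $C^0$, and polynomially bounded in every $C^j$. By the interpolation inequality $\|f\|_{C^j}^2\le C\|f\|_{C^0}\|f\|_{C^{2j}}$ on a small square, it is exponentially small in every $C^j$. So $a_{n+1}-a_n\to\gamma$ in $C^\infty$. This proves Theorem 2.2. ∎

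*Proof of Corollary 2.3.* Consider $Y_t:=\log W_t-at$ under $\mathrm P^q_t$. By (6.1), its characteristic function at small $\omega$ is
$$\frac{c(q+i\omega)}{c(q)}\exp\big\{t[-\tfrac12\gamma''(q)\omega^2+O(\omega^3)]\big\}+O(e^{-\delta t}).$$
On compact sets that exclude $0$, it is exponentially small. This follows from Theorem 5.1 and the norm continuity of $z\mapsto Q_1^z$.

Let $f$ be continuous and integrable, with compactly supported Fourier transform. Fourier inversion gives
$$\sqrt{2\pi t\gamma''(q)}\ \mathrm E_t^qf(Y_t)\to\int f,\qquad \sup_y|\mathrm E^q_tf(Y_t-y)|\le Ct^{-1/2}.$$
As in the classical local limit theorem [5, Chapter 10], the law of $Y_t$ multiplied by $\sqrt{2\pi t\gamma''(q)}$ converges vaguely to Lebesgue measure. It also has uniformly bounded mass on unit intervals. Now use
$$\mathrm P\{W_t>e^{at}\}=e^{-qat}\,\mathrm EW_t^q\cdot\mathrm E_t^q(e^{-qY_t};Y_t>0).$$
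The last assertion follows from Theorem 2.1 and Lemma 3.1(c). ∎

## 7. Preliminaries for the proofs of Theorems 2.4 and 2.5

From now on $d\ge3$, $b\le b_c$ and $\theta:=q_*(b)\ge q_c$. Write $W^*:=\sup_tW_t$ and $m^*:=\sup_tm_t$.

We use the following theorem of Birkner and Sun ([2, Theorem 1.3] for $d\ge4$, and [3, Theorem 1.2] for $d=3$). *There is $b'>b_2$ such that, for independent rate-one simple random walks $X$ and $Y$,*
$$\sup_t\mathrm E^Xe^{b'L_t(X,Y)}<\infty\qquad\text{for almost every }Y.\tag{7.1}$$

**Lemma 7.1.** *The martingale $W$ is uniformly integrable, and $W_\infty>0$ a.s.*

*Proof.* For $b\le b_2$ we use Birkner's criterion [1]. Under the size-biased law, the noise has a drift along an independent walk $Y$. The conditional mean of $W_t$ given $Y$ is then $\mathrm E^Xe^{bL_t}$. By (7.1), the size-biased laws of $W_t$ are tight, which is uniform integrability.

For $b>b_2$ we use a truncated Green function, as in [17]. Choose $R$ such that $g:=\int_0^Rp_{2s}\,ds$ satisfies $bg(0)>1$. Let
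$$H_t:=\sum_{x,y}U_t(x)U_t(y)g(x-y)\le RW_tm_t .$$
Since $2\mathscr Lg=p_{2R}-\delta_0$, the drift of $H$ is at least $(bg(0)-1)\|U_t\|_2^2$. The drift of $W^2$ is $b\|U_t\|_2^2$. Let $\tau$ be the time at which $W$ hits $y>1$. Comparing the two drifts up to time $\tau$ gives
$$y^2\,\mathrm P\{\tau<\infty\}\le1+C\,\mathrm E\big((W^*\wedge y)\,m^*\big).$$
The right side is $o(y)$, because $m^*$ is integrable by (4.1). Let $y\to\infty$ in the identity $1=y\,\mathrm P\{\tau<\infty\}+\mathrm E(W_\infty;\tau=\infty)$. It follows that $\mathrm EW_\infty=1$.

In both cases, $\{W_\infty=0\}$ is a tail event of probability less than one. ∎

Let $\tau_j$ be the time at which $W$ hits $2^j$, so that $\tau_0=0$. For $z\ge0$ and $\eta\in(0,1)$, define
$$a_j(z):=\mathrm E(e^{-z\tau_j};\ \tau_j<\infty),\qquad a_j'(z):=\mathrm E(e^{-z\tau_j};\ \tau_j<\infty,\ m_{\tau_j}\ge\eta2^j).$$

**Lemma 7.2.** *For some $\eta>0$ and all $j,z$,*
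$$a_{j+1}(z)\le a_j'(z)+2^{-\theta-2}a_j(z).\tag{7.2}$$
*Moreover, $a_j(\gamma(q))\le C2^{-jq}$ uniformly for $q\in[\theta,\theta+1]$. In particular, $\mathrm P\{W^*>y\}\le Cy^{-\theta}$.*

*Proof.* Let $v$ be a probability vector. The martingale $\|vK_t\|_1$ converges in $L^1$ to $\sum_xv(x)W^x_\infty$, where $W_\infty^x$ is the translate of $W_\infty$. As in Lemma 5.2, this average tends to $1$ in $L^1$ as $\|v\|_\infty\to0$. So by Doob's inequality, the mass doubles with probability at most $2^{-\theta-2}$ when $\|v\|_\infty<\eta$, provided that $\eta$ is small. The strong Markov property gives (7.2). By Lemma 3.1(a), $a_j'(\gamma(q))\le(\eta2^j)^{-q}$. The remaining claims follow by induction on $j$. ∎

**Lemma 7.3.** *If $1<q<\theta$, then $\mathrm E\|vK_t\|_q^q\le C(1+t)^{-d(q-1)/2}$ for all probability vectors $v$.*

*Proof.* By Minkowski's inequality we may take $v=\delta_0$.

Let $A$ be a random matrix with translation-invariant law, and put $R(x):=\sum_y|A(x,y)|$. Let $[A]_q$ be the norm of $f\mapsto Af$, from $\ell^q$ to $L^q(\mathrm P;\ell^q)$. With $e_\xi(x):=e^{i\xi\cdot x}$, we have
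$$[A]_q\le\|R(0)\|_{L^q},\qquad [A]_2^2\le\sup_\xi\mathrm E|Ae_\xi(0)|^2.\tag{7.3}$$
The first bound follows by summing $|Af(x)|^q\le R(x)^{q-1}\sum_y|A(x,y)||f(y)|^q$ over $x$. The second, which we need only for bounded $R$, follows from Plancherel's theorem.

Take $A_t:=K_{0,t}(K_{t,2t}-P_t)$. Then $R(0)\le2W^*$, and
$$A_te_\xi(0)=\sqrt b\sum_y\int_t^{2t}U_s(y)\,(P_{2t-s}e_\xi)(y)\,dB_s(y).$$
The quadratic variation of this integral is at most $\langle W\rangle_{2t}-\langle W\rangle_t$. By the Burkholder–Davis–Gundy inequality and Lemma 7.2, $\sup_\xi\mathrm E|A_te_\xi(0)|\to0$.

Let $A_t'$ be $A_t$ with the rows where $R(x)>L$ replaced by zero. By (7.3), $[A_t-A_t']_q$ is small for large $L$, uniformly in $t$. For fixed $L$ we have $[A'_t]_2\to0$, while $[A'_t]_1$ and $[A_t']_\infty$ are at most $L$. The Riesz–Thorin theorem now shows that $[A_t]_q\to0$.

Finally, $f:=K_{2t,3t}\delta_0$ has the law of $U_t$, and $K_{0,3t}\delta_0=K_{0,t}P_tf+A_tf$. So $D(t):=(\mathrm E\|U_t\|_q^q)^{1/q}$ satisfies
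$$D(3t)\le\|W^*\|_{L^q}^2\,\|p_t\|_q+[A_t]_q\,D(t).$$
Iteration gives $D(t)\le C\|p_t\|_q$. ∎

Define $\Sigma_q(z):=\sum_{j\ge0}2^{jq}a_j(z)$.

**Lemma 7.4.** *Suppose that $\theta>q_c$, and let $q\in(q_c,\theta]$. For all $z,\varepsilon>0$,*
$$\int_0^\infty e^{-zt}\,\mathrm EJ_q(U_t)\,dt\le C\,\Sigma_q(z),\tag{7.4}$$
*and*
$$\varepsilon\,\Sigma_q(z)\le c\quad\Longrightarrow\quad\gamma(q,b+\varepsilon)\le z.\tag{7.5}$$

*Proof.* Fix $q_1\in(q_c,q\wedge2)$. If $\|w\|_1\le2$, then $J_q(w)\le C\|w\|_{q_1}^{q_1}$. The bound of Lemma 7.3 at exponent $q_1$ is integrable in time. Apply it on each interval $[\tau_j,\tau_{j+1})$, with $v=2^{-j}U_{\tau_j}$. This gives (7.4).

Let $n_\varepsilon(t)$ be $\mathrm EW_t^q$ at noise level $b+\varepsilon$. By (3.5) and (3.6),
$$n_\varepsilon(t)\le n_0(t)+C\varepsilon\int_0^t\mathrm EJ_q(U_s)\,n_\varepsilon(t-s)\,ds .$$
The function $e^{-zt}n_0(t)$ is bounded, since $\gamma(q,b)=0$. If $\varepsilon\Sigma_q(z)$ is small, then (7.4) shows that $e^{-zt}n_\varepsilon(t)$ is bounded too. ∎

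## 8. Proof of Theorem 2.4

For $b\le b_c$ we have $q_*(b)=\max\{q:\gamma(q,b)=0\}$. By (3.4), the product $(q_*(b)-1)b$ is nonincreasing on $(0,b_c]$. So $q_*$ is strictly decreasing, and tends to infinity as $b\downarrow0$. It is left-continuous because $\gamma$ is continuous.

Suppose that $q_c<q<q_*(b)$. Then $\Sigma_q(0)<\infty$, by Lemma 7.2. Letting $z\downarrow0$ in (7.5) shows that $\gamma(q,b+\varepsilon)=0$ for small $\varepsilon$. Hence $b+\varepsilon\le b_c$ and $q_*(b+\varepsilon)\ge q$. This proves that $q_*$ is right-continuous on $(0,b_c)$. It also rules out $q_*(b_c)>q_c$, so that $q_*(b_c)=q_c$. ∎

## 9. Proof of Theorem 2.5

Fix $b<b_c$, so that $\theta=q_*(b)>q_c$ and $b=b_\theta$. Write $\Sigma:=\Sigma_\theta$, and define
$$\alpha:=\frac{d(\theta-1)}2-1>0,\qquad\psi(z):=z\int_0^\infty e^{-zt}(1+t)^{-\alpha}\,dt .$$
The function $\psi$ is increasing. As $z\downarrow0$, it is of order $z^\alpha$, $z\log(1/z)$ or $z$, according as $\alpha<1$, $\alpha=1$ or $\alpha>1$.

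For $0<\varepsilon\le1$, Lemma 7.2 and (3.4) give
$$\Sigma\big(\gamma(\theta+\varepsilon,b)\big)\le\frac C\varepsilon,\qquad 0<\gamma(\theta+\varepsilon,b)\le2\gamma\Big(\theta,\ b+\frac{b\varepsilon}{\theta-1}\Big).\tag{9.1}$$
The first bound shows that $\Sigma(z)<\infty$ for $z>0$. The second, together with (7.5), shows that $\Sigma(z)\to\infty$ as $z\downarrow0$.

**Proposition 9.1.** *$\Sigma(z)\asymp1/\psi(z)$ for $0<z\le1$.*

*Proof of Theorem 2.5.* The proposition and the first bound in (9.1) give $\gamma(\theta+\varepsilon,b)\ge\psi^{-1}(c\varepsilon)$. The proposition and (7.5) give $\gamma(\theta,b+\varepsilon)\le\psi^{-1}(C\varepsilon)$. By the second bound in (9.1), both quantities are of order $\psi^{-1}(\varepsilon)$. Finally, $\alpha=1$ exactly when $\theta=1+4/d$. ∎

*Proof of Proposition 9.1.* We construct a harmonic function of degree $\theta$, and then decompose its conserved mean along the times $\tau_j$.

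*Step 1: comparable transforms.* For nonnegative $v\in\ell^1$, define
$$A_v(z):=\int_0^\infty e^{-zt}\,\mathrm E\|vK_t\|_\theta^\theta\,dt,\qquad \Lambda(z):=\int_0^\infty e^{-zt}\,\mathrm E\big(m_t^\theta;\ m_t\ge\eta W_t/4\big)\,dt .$$
Put $\Sigma'(z):=\sum_j2^{j\theta}a_j'(z)\ge1$. We claim that, for $0<z\le1$,
$$\Lambda(z)\le A_{\delta_0}(z)\le\int_0^\infty e^{-zt}\,\mathrm EJ_\theta(U_t)\,dt\le C\Sigma(z)\le C\Sigma'(z)\le C\Lambda(z).\tag{9.2}$$
The first two inequalities are clear, and the next two follow from (7.4) and (7.2).

For the last, suppose that $m_{\tau_j}\ge\eta2^j$. The quadratic variation of $\log W$ grows at rate at most $b$. Together with (3.1), this shows that with conditional probability at least $1/2$, the following holds for a fixed short time after $\tau_j$: the mass stays below $2^{j+1}$, and the maximum stays above $\eta2^{j-1}$. These time intervals are disjoint for different $j$. This proves (9.2).

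*Step 2: a harmonic function.* The map $v\mapsto A_v(z)^{1/\theta}$ is nondecreasing, sublinear and translation invariant. In particular it is at most $\|v\|_1A_{\delta_0}(z)^{1/\theta}$. So along some sequence $z\downarrow0$, the limit
$$h(v):=\lim A_v(z)/A_{\delta_0}(z)$$
exists for all $v$. It is nondecreasing and homogeneous of degree $\theta$, and $h(\delta_0)=1$. Since $A_{\delta_0}(z)\to\infty$, the Markov property and dominated convergence give $\mathrm Eh(vK_t)=h(v)$.

*Step 3: bounds on $h$.* Apply (3.5) with $q=\theta$, $b'=0$, $b''=b$ and $f=\delta_y$, and sum over $y$. We obtain
$$\mathrm E\|vK_t\|_\theta^\theta=\|vP_t\|_\theta^\theta+\frac{b\theta(\theta-1)}2\int_0^t\mathrm E\sum_y\Phi\big(vP_s,\,U_{t-s}(\cdot-y)\big)\,ds.\tag{9.3}$$
The function $\Phi$ is symmetric. So (3.6), applied to counting measure on the translates of $vP_s$, bounds the sum over $y$ by $\|vP_s\|_\theta^\theta\,J_\theta(U_{t-s})$. Take Laplace transforms and use (9.2) to get
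$$h(v)\le C\int_0^\infty\|vP_s\|_\theta^\theta\,ds.\tag{9.4}$$

For a lower bound, let $v$ be a probability vector supported in a ball of radius $R\sqrt{1+T}$. Let $s\ge T$ and $w:=vP_s$. Consider a profile $\rho$ whose maximum $m$ is at least $\eta\|\rho\|_1/4$. Keeping only the maximizing site gives
$$\sum_y\Phi\big(w,\rho(\cdot-y)\big)\ge\begin{cases}m^\theta\,\|w\|_\theta^\theta&\text{if }\theta\ge2,\\ c\,m^\theta\,\|w\|_\infty^{\theta-2}\|w\|_2^2&\text{if }\theta<2.\end{cases}$$
Now $\|w\|_\infty\le C(1+s)^{-d/2}$, and half of the mass of $w$ lies in a ball of volume $C_R(1+s)^{d/2}$. So both expressions are at least $c_Rm^\theta(1+s)^{-1-\alpha}$. By (9.3),
$$A_v(z)\ge c_R\,\Lambda(z)\int_T^\infty e^{-zs}(1+s)^{-1-\alpha}\,ds .$$
In view of (9.2), this yields
$$h(v)\ge c_R(1+T)^{-\alpha}.\tag{9.5}$$

*Step 4: the time needed to double the mass.* Let $v$ be any probability vector, and let $\tau$ be the time at which $\|vK_t\|_1$ hits $2$. Put $G_v(t):=\mathrm E(h(vK_t);\tau>t)$. We claim that
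$$G_v(t)\le C(1+t)^{-\alpha},\qquad\text{and}\qquad G_v(t)\ge c(1+t)^{-\alpha}\quad\text{if }\|v\|_\infty\ge\eta.\tag{9.6}$$

For the upper bound, apply (9.4) to $vK_t$. On $\{\tau>t\}$, the part of the integral with $s\ge t$ is at most $C(1+t)^{-\alpha}$. For $s\le t$, choose $q\in(1,\theta)$ with $d(\theta-q)/2<1$. On the same event,
$$\|vK_tP_s\|_\theta^\theta\le C(1+s)^{-d(\theta-q)/2}\,\|vK_t\|_q^q .$$
By Lemma 7.3, the expected integral over $s\le t$ is at most
$$C(1+t)^{1-d(\theta-q)/2-d(q-1)/2}=C(1+t)^{-\alpha}.$$

For the lower bound, suppose that $v(x)\ge\eta$. By Doob's inequality, $\mathrm P\{\tau=\infty\}\ge1/2$. By Lemma 7.1 there is $c_0>0$ such that $\inf_s\|\delta_xK_s\|_1\ge2c_0$ with probability at least $9/10$. By Markov's inequality, if $R$ is large, then with probability at least $9/10$ the profile $\delta_xK_t$ has mass at most $c_0$ outside the ball of radius $R\sqrt{1+t}$ about $x$. All three events occur together with probability at least $3/10$. On their intersection, (9.5) gives $h(vK_t)\ge c(1+t)^{-\alpha}$.

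*Step 5: conclusion.* Put $v_j:=2^{-j}U_{\tau_j}$. Since $\mathrm Eh(U_t)=1$, the strong Markov property gives
$$\frac1z=\int_0^\infty e^{-zt}\,\mathrm Eh(U_t)\,dt=\sum_{j\ge0}2^{j\theta}\,\mathrm E\Big(e^{-z\tau_j}\int_0^\infty e^{-zt}G_{v_j}(t)\,dt;\ \tau_j<\infty\Big).$$
By (9.6), $c\,\Sigma'(z)\psi(z)\le1\le C\,\Sigma(z)\psi(z)$. The proposition now follows from (9.2). ∎

## References

[1] Birkner, M. (2004). A condition for weak disorder for directed polymers in random environment. *Electron. Commun. Probab.* **9** 22–25.

[2] Birkner, M. and Sun, R. (2010). Annealed vs quenched critical points for a random walk pinning model. *Ann. Inst. Henri Poincaré Probab. Stat.* **46** 414–441.

[3] Birkner, M. and Sun, R. (2011). Disorder relevance for the random walk pinning model in dimension 3. *Ann. Inst. Henri Poincaré Probab. Stat.* **47** 259–293.

[4] Borodin, A. and Corwin, I. (2014). Moments and Lyapunov exponents for the parabolic Anderson model. *Ann. Appl. Probab.* **24** 1172–1198.

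[5] Breiman, L. (1968). *Probability.* Addison-Wesley, Reading, MA.

[6] Carmona, R. A. and Molchanov, S. A. (1994). Parabolic Anderson problem and intermittency. *Mem. Amer. Math. Soc.* **108**.

[7] Comets, F. and Vargas, V. (2006). Majorizing multiplicative cascades for directed polymers in random media. *ALEA* **2** 267–277.

[8] Cranston, M., Gauthier, D. and Mountford, T. S. (2010). On large deviations for the parabolic Anderson model. *Probab. Theory Related Fields* **147** 349–378.

[9] Cranston, M., Mountford, T. S. and Shiga, T. (2002). Lyapunov exponents for the parabolic Anderson model. *Acta Math. Univ. Comenian.* **71** 163–188.

[10] Das, S. and Tsai, L.-C. (2021). Fractional moments of the stochastic heat equation. *Ann. Inst. Henri Poincaré Probab. Stat.* **57** 778–799.

[11] Derrida, B. and Spohn, H. (1988). Polymers on disordered trees, spin glasses, and traveling waves. *J. Stat. Phys.* **51** 817–840.

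[12] Georgiou, N., Joseph, M., Khoshnevisan, D. and Shiu, S.-Y. (2015). Semi-discrete semi-linear parabolic SPDEs. *Ann. Appl. Probab.* **25** 2959–3006.

[13] Greven, A. and den Hollander, F. (2007). Phase transitions for the long-time behavior of interacting diffusions. *Ann. Probab.* **35** 1250–1306.

[14] Guivarc'h, Y. and Le Page, É. (2016). Spectral gap properties for linear random walks and Pareto's asymptotics for affine stochastic recursions. *Ann. Inst. Henri Poincaré Probab. Stat.* **52** 503–574.

[15] Junk, S. (2022). Fluctuations of partition functions of directed polymers in weak disorder beyond the $L^2$-phase. arXiv:2202.02907.

[16] Junk, S. (2023). Local limit theorem for directed polymers beyond the $L^2$-phase. arXiv:2307.05097.

[17] Junk, S. and Lacoin, H. (2024). Strong disorder and very strong disorder are equivalent for directed polymers. arXiv:2402.02562.

[18] Junk, S. and Lacoin, H. (2025). The tail distribution of the partition function for directed polymers in the weak disorder phase. *Comm. Math. Phys.* **406**.

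[19] Junk, S. and Lacoin, H. (2026). Local limit theorem for directed polymers in a random environment in the full weak disorder regime. arXiv:2611.02998.

[20] Kato, T. (1976). *Perturbation Theory for Linear Operators*, 2nd ed. Springer, Berlin.

[21] Lacoin, H. (2010). New bounds for the free energy of directed polymers in dimension 1+1 and 1+2. *Comm. Math. Phys.* **294** 471–503.

[22] Lacoin, H. (2025). The localization transition for the directed polymer in a random environment is smooth. arXiv:2505.13382.

[23] Nelson, E. (1973). The free Markoff field. *J. Funct. Anal.* **12** 211–227.

[24] Nussbaum, R. D. (1970). The radius of the essential spectrum. *Duke Math. J.* **37** 473–478.
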